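# Splitting off the structure sheaf: a first step of the noncommutative minimal model program for all Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex Fano manifold of any dimension. We prove that the orthogonal complement $\mathcal O_X^\perp\subset \mathrm D^b(X)$ admits a Bridgeland stability condition with a mass-Hom bound. In particular, the Kuznetsov component of every Fano manifold of index one has stability conditions with proper moduli spaces. We also construct a path from a geometric stability condition on $X$ to a boundary point of the space of augmented stability conditions with underlying decomposition $\langle\mathcal O_X^\perp,\mathcal O_X\rangle$. The proof descends t-structures along Frobenius and uses the positivity of the F-signature.

## 1. Introduction

Halpern-Leistner and Robotis [HLR] enlarge the quotient $\operatorname{Stab}(\mathcal C)/\mathbb C$ of Bridgeland's stability manifold to a space $\mathcal A\!\operatorname{Stab}(\mathcal C)$ of augmented stability conditions. A generic boundary point records a semiorthogonal decomposition of $\mathcal C$ and a stability condition on each factor. Their motivation is the noncommutative minimal model program [HL], which predicts that the natural decompositions of $\mathrm D^b(X)$ are limits of paths in $\operatorname{Stab}(X)$.

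By Li's theorem [Li2], the interior of this space is never empty for $\mathcal C=\mathrm D^b(X)$. Boundary points are harder to find, because stability conditions do not restrict to semiorthogonal components. A phantom, for instance, has none. Constructing stability conditions on components is one of the open problems listed in [L+].

The basic case is that of a Fano manifold. Kodaira vanishing gives a decomposition
$$\mathrm D^b(X)=\langle \mathcal O_X^\perp,\mathcal O_X\rangle,\qquad \mathcal O_X^\perp=\{E: \mathrm R\Gamma(X,E)=0\}.\tag{1.1}$$
When $X$ has index one, $\mathcal O_X^\perp$ is its Kuznetsov component. Stability conditions on such categories have so far been constructed family by family, using special geometry or explicit equations. In this paper we treat all Fano manifolds at once.

### Main results

**Theorem A.** *For every smooth complex Fano variety $X$, the category $\mathcal O_X^\perp$ admits a numerical stability condition with a mass-Hom bound, and hence with the support property on its full numerical Grothendieck group.*

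A stability condition on $X$ is *geometric* if all skyscraper sheaves are stable of the same phase.

**Theorem B.** *For every smooth complex Fano variety $X$, there is a path $[0,\infty)\to\operatorname{Stab}(X)$ of numerical stability conditions with mass-Hom bounds such that:*

1. *its initial point is geometric;*
2. *for large times, every stable object either lies in $\mathcal O_X^\perp$ or is a shift of $\mathcal O_X$; and*
3. *it converges in $\mathcal A\!\operatorname{Stab}(X)$ to a generic admissible point whose underlying decomposition is (1.1).*

The existence theorem for moduli spaces, [HLR, Thm. B], now applies.

**Corollary C.** *The Kuznetsov component of every complex Fano manifold of index one has a stability condition for which the semistable objects of each class and phase have a proper good moduli space.*

For $X$ of index $i>1$, we remove one line bundle and not all $i$ of them. We do not claim that the path in Theorem B solves the quantum differential equation, or that it lies in the distinguished component of [L+].

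### The role of Frobenius

Our aim is to make $\mathcal O_X$ much lighter than every other stable object. We can then let its mass tend to zero, or rotate its phase indefinitely. This requires a Bogomolov–Gieseker inequality that is *sharp* at $\mathcal O_X$, whereas large volume stability conditions give inequalities with error terms. The proof has three parts.

1. We let difference operators act on Li's stability conditions. This produces t-structures that interpolate between Bridgeland stability and slope stability (Section 3).
2. In characteristic $p$, pullback by the $q$-power Frobenius multiplies slopes by $q$, which makes the error terms negligible. Our t-structures descend along Frobenius, up to a controlled loss, because $T_X$ has positive minimal slope (Section 4).
3. Positivity of the F-signature shows that every light stable object near $\mathcal O_X$ has nonzero maps both to and from $\mathcal O_X$, and so equals it (Section 5).

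The resulting stability conditions are then lifted to characteristic zero.

### Related work

1. Stability conditions were constructed on Kuznetsov components of Fano threefolds of Picard rank one and of cubic fourfolds in [BLMS], and of Gushel–Mukai varieties in [PPZ].
2. Wu [Wu] treats hypersurfaces of degrees $3$, $4$ and $6$, quartic double fivefolds, and intersections of three quadrics. Aravena, Liu and Tevelev [ALT] treat all Fano hypersurfaces. These works obtain the full Kuznetsov component in every index, and Gepner symmetry for hypersurfaces. They depend on the defining equations.
3. Bounded t-structures on semiorthogonal components are constructed in [KLP]. The noncommutative minimal model program for particular Fano varieties is studied in [KRZ].

We build on several existing ideas. The ordering of a stability condition against its twists, and the use of the imaginary part of the central charge on its own, come from Li [Li1, Li2]. The quadratic form in Proposition 3.4 is modelled on Y. Liu's [Liu]. Proposition 4.2 is an approximate version of Polishchuk's method of inducing t-structures [Po]. Frobenius was used to prove Bogomolov's inequality by Langer [La]; see also [LLPZ]. Quotients by massless objects are studied in [BPPW]. Proposition 2.4 is Langton's argument in the form of [AP]; a deformation theorem of this kind has been announced by Li, Macrì, Perry, Stellari and Zhao.

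## 2. Preliminaries

### 2.1. Conventions

Throughout, $X$ is a smooth projective variety of dimension $n$ over an algebraically closed field. We assume $n\ge2$, since $\mathbb P^1$ is treated in [HLR]. We write $\mathrm D^{\le 0}$ for the standard aisle of $\mathrm D^b(X)$ and $\mathcal O_{\rm pt}$ for any skyscraper sheaf.

Stability conditions $\sigma=(Z,\mathcal P)$ satisfy the support property for a given lattice, and $\|E\|$ is the norm of the class of $E$. A *mass-Hom bound* means that $\dim\operatorname{Ext}^*(A,E)\le C_A\,m_\sigma(E)$ for all $A$ and $E$. It is constant on connected components [HLR, §2.2]. For numerical $\sigma$, it implies the full support property [Ch].

We use two forms of the deformation theorem.

- If $|Z'-Z|\le\sin(\pi\theta)|Z|$ on semistable objects and $\theta<1/8$, then the segment from $Z$ to $Z'$ lifts, and the slicing moves by at most $\theta$ [Br, Thm. 7.1].
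- If a quadratic form is nonnegative on semistable objects, then every path of central charges on whose kernels it is negative definite lifts, and the form stays nonnegative on semistable objects [Ba], [BMS, App. A].

If $\operatorname{Im}Z$ is constant along a path, so is the heart $\mathcal P(0,1]$. If $Z$ takes values in $\mathbb Q[i]$, this heart is noetherian [AP, Prop. 5.0.1].

### 2.2. Cuts

An *aisle* is the nonpositive part $\mathcal D$ of a bounded t-structure. Its heart is $\mathcal D\cap\mathcal D^\perp[1]$. A family of aisles is *close* if $\mathcal D[1]\subset\mathcal D'$ for any two of its members.

**Lemma 2.1.** *Let $\mathcal D_1,\mathcal D_2,\mathcal D_3$ be close, with $\mathcal D_3\subset\mathcal D_2$. Let $G\in\mathcal D_1$, and let $Q$ be the truncation of $G$ to $\mathcal D_2^\perp$. Then $Q$ lies in the heart of $\mathcal D_1$, and $Q[1]$ lies in the heart of $\mathcal D_3$.*

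*In particular, two stability conditions with the same central charge are equal if their aisles $\mathcal P(>t)$ are close for some $t$.*

*Proof.* The object $Q$ is an extension of $G$ and an object of $\mathcal D_2[1]$. So $Q\in\mathcal D_1$ and $Q[1]\in\mathcal D_3$. It is right orthogonal to $\mathcal D_2$, which contains $\mathcal D_1[1]$ and $\mathcal D_3$. This proves the first claim. In the second, $Z(Q)$ would lie in two disjoint half-planes unless $Q=0$. $\square$

A *cut* is an aisle together with a homomorphism $B:\mathrm K_0\to\mathbb R$ that is nonnegative on the heart. The main example is $(\mathcal P(>0),\operatorname{Im}Z)$. Given a cut, we put
$$h^i(G)=B\big(H^i_{\mathcal D}(G)\big)\ge0,\qquad h(G)=\sum_i h^i(G).$$

**Lemma 2.2.** *Consider three cuts with $\mathcal D_1\subset\mathcal D_2\subset\mathcal D_3\subset\mathcal D_1[-1]$ and $B_2=B_1+B_3$. In the sequence*
$$\dots,\ h^i_1(G),\ h^i_2(G),\ h^i_3(G),\ h_1^{i+1}(G),\ \dots$$
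*each term is at most the sum of its two neighbours.*

*Proof.* The shifts of the three aisles form a chain, which filters $G$. Each graded piece lies in three consecutive hearts. It contributes numbers $a,\,a+b,\,b$, with $a,b\ge0$, to three consecutive terms. $\square$

### 2.3. A criterion for Harder–Narasimhan filtrations

Two nested torsion classes in a heart $\mathcal A$ give each $E\in\mathcal A$ a three-step filtration. We denote its graded pieces by $E_+$ (the subobject), $E_0$, and $E_-$ (the quotient).

**Lemma 2.3.** *Let $Z=\ell+i\beta$ be a stability function on $\mathcal A$ such that, for all $E\in\mathcal A$,*
$$\|E_+\|\le-C\ell(E_+),\quad \|E_0\|\le C\beta(E_0),\quad\|E_-\|\le C\ell(E_-),\quad |\ell(E_0)|\le C'\beta(E_0).$$
*Then $(Z,\mathcal A)$ is a stability condition, and every semistable $E\in\mathcal A$ satisfies*
$$|Z(E_+)|+|Z(E_0)|+|Z(E_-)|\le(2C'+4)\,|Z(E)|.\tag{2.1}$$

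*Proof.* Let $A\subset E$. Then $E_+/A_+$ lies in the smaller torsion class, so $|\ell(A_+)|\le|\ell(E_+)|$. Also $\beta(A_0)\le\beta(E)$. An upper bound on $\ell(A)$ therefore bounds the classes of all three pieces of $A$. So the Harder–Narasimhan polygon of $E$ has finitely many vertices on its left side, and HN filtrations exist by [Ba, §3].

If $E$ is semistable, comparing its phase with that of $E_+$ gives $|\ell(E_+)|\le|Z(E)|$. It follows that $\ell(E_-)\le(C'+2)|Z(E)|$. This gives (2.1), and with it the support property. $\square$

### 2.4. Lifting to characteristic zero

Let $\mathcal X$ be smooth and projective, with polarization $H$, over a complete discrete valuation ring. Let $\mathbb K$ be the fraction field, and assume that the residue field $k$ is algebraically closed. On both fibres we use the lattice $\Lambda$ of the numbers $\int\operatorname{ch}_i(E)H^j\operatorname{td}_l$, which are constant in families.

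A *model* of $E\in\mathrm D^b(\mathcal X_{\overline{\mathbb K}})$ is a perfect complex $\mathcal E$ over the ring of integers of a finite extension of $\mathbb K$, with geometric generic fibre $E$. Models always exist.

**Proposition 2.4.** *Each $\tau\in\operatorname{Stab}_\Lambda(\mathcal X_k)$ determines $\tilde\tau\in\operatorname{Stab}_\Lambda(\mathcal X_{\overline{\mathbb K}})$ with the same central charge. An object is $\tilde\tau$-semistable of phase $\phi$ if and only if it has a model whose special fibre is $\tau$-semistable of phase $\phi$. If that special fibre is stable, so is the object. The map $\tau\mapsto\tilde\tau$ is continuous and preserves mass-Hom bounds.*

*Proof.* Hom-vanishing and mass-Hom bounds follow from semicontinuity, and the support property is inherited.

We construct an HN filtration of $E$ by induction on the mass $m_0$ of the special fibre of a given model. Only finitely many masses lie below any bound. Let $\phi_0$ be the lowest phase of that special fibre, and consider all models with $m(\mathcal E_k)\le m_0$ and $\phi^-(\mathcal E_k)\ge\phi_0$. Write $A\to\mathcal E_k\to N$ for the triangle defined by the first HN factor $A$. Choose $\mathcal E$ so that $(\phi(A),|Z(A)|)$ is lexicographically minimal.

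Let $\mathcal E^1$ be the fibre of $\mathcal E\to i_*N$, where $i$ is the inclusion of the special fibre. There is a triangle $N\to\mathcal E^1_k\to A$. By the triangle inequality for mass [HLR2], $\mathcal E^1$ is among the models considered. The HN factor of $\mathcal E^1_k$ of phase $\phi(A)$ injects into $A$, so it equals $A$ by minimality. Thus $\mathcal E^1_k=A\oplus N$.

Iterating gives a tower $\cdots\to\mathcal E^2\to\mathcal E^1\to\mathcal E$ whose transition maps on special fibres are the projections onto $A$. Restriction to the special fibre commutes with homotopy limits, so $\operatorname{holim}\mathcal E^j$ has special fibre $A$. Its restrictions to all infinitesimal neighbourhoods of $\mathcal X_k$ are therefore perfect. Grothendieck's existence theorem [Lu, §8.5] now lifts $A\to\mathcal E_k$ to a map of perfect complexes.

The cone of this map has special fibre $N$. Its generic fibre has an HN filtration by induction, and the phases are less than $\phi(A)$ by semicontinuity. This completes the filtration of $E$.

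Semicontinuity also bounds the $\tilde\tau$-phases of $E$ by the $\tau$-phases of any special fibre, which gives continuity. Finally, a nonzero subobject $E'\subset E$ of the same phase gives a nonzero map between semistable special fibres. If the target is stable, this map is surjective. Then $|Z(E')|\ge|Z(E)|$, so $E'=E$. $\square$

## 3. Difference operators on stability conditions

Fix a very ample $H$, with line bundle $\mathcal O(1)$. In this section the lattice is that of Hilbert polynomials. For a functional $B$, put
$$\Delta B(E)=B(E)-B(E(-1)).$$
Then $\Delta^{n+1}=0$. If $B(\mathcal O_{\rm pt})\ne0$, then $B,\Delta B,\dots,\Delta^nB$ is a basis of the real functionals.

We write $\sigma\preceq\sigma'$ if $\mathcal P(>t)\subset\mathcal P'(>t)$ for all $t$. We write $\sigma+c$ for $\sigma$ with all phases increased by $c$. Finally, $\sigma^{(j)}$ is the stability condition that gives $E$ the phases and charge that $\sigma$ gives $E(j)$.

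### 3.1. The starting point

**Theorem 3.1** (Li [Li2]; over any field and with the mass-Hom bound, [L+]). *For every $\epsilon>0$ there is a geometric stability condition $\sigma$ on $X$, with a mass-Hom bound, such that the slicings of $\sigma$ and $\sigma^{(1)}$ are at distance less than $\epsilon$.*

These are the stability conditions $\tilde\sigma_X^{a,b}$ of [L+] for suitable large $a$. The distance estimate is the one underlying Li's restriction argument. On a power of an elliptic curve, the family $\sigma^{a,b}$ is continuous, twisting translates $b$, and isogenies rescale $(a,b)$. Passing to $\mathbb P^N$ and then to $X$ does not increase distances.

Fix such a $\sigma=(Z,\mathcal P)$ with $\epsilon=1/2n$. After a rotation and a small deformation, we may assume that $Z$ takes values in $\mathbb Q[i]$ and that points have phase $1/2$. Put $\mathcal D=\mathcal P(>0)$ and $B=\operatorname{Im}Z$.

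The condition $\sigma^{(1)}\preceq\sigma+1$ implies $\sigma\preceq\sigma^{(1)}$. Indeed, the Koszul complex builds $E(1)$ out of the objects $E(-j)[j]$ with $j\ge0$.

**Lemma 3.2.** *For a coherent sheaf $\mathcal F$, a vector bundle $V$ and $j\gg0$, one has $\mathcal F(j)\in\mathcal P(>0)$ and $V(-j)[n]\in\mathcal P(<1)$.*

*Proof.* We induct on $\dim\mathcal F$; dimension zero is clear. For $j\gg0$, the cone of a general linear form $\mathcal F(j-1)\to\mathcal F(j)$ lies in $\mathcal D$. The induced maps on $H^i_{\mathcal D}$ are then surjective for $i\ge1$. The heart is noetherian, so the truncation $Q$ of $\mathcal F(j)$ to $\mathcal D^\perp$ is eventually independent of $j$.

Since $\operatorname{Hom}(\mathcal O_{\rm pt}[i],Q)=0$ for $i\ge0$, we have $Q^\vee\otimes\omega_X[n]\in\mathrm D^{\le-1}$. Serre duality and Serre vanishing give $\operatorname{Hom}(\mathcal F(j),Q)=0$ for $j\gg0$. Hence $Q=0$.

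The second claim is the first one for the stability condition dual to $\sigma$ under $E\mapsto E^\vee[n]$. $\square$

**Lemma 3.3.** *Let $h^i$ be defined by the cut $(\mathcal D,B)$. Then $m_\sigma(G)\le C\sum_{|j|\le n}h(G(j))$ for all $G$. For each vector bundle $V$ there are $C_V$ and $j_0$ such that, for all $G$ and $d$,*
$$\sum_{i>d}\dim H^i(X,G\otimes V)\le C_V\sum_{|j|\le j_0}\ \sum_{i>d}h^i(G(j)).$$
*The same holds with $i<d$ on both sides.*

*Proof.* Filter $G$ by the shifts of the chain
$$\mathcal D[1]\subset\mathcal P(>\tfrac12)\subset\mathcal D(n)\subset\dots\subset\mathcal D(1)\subset\mathcal D.$$
A graded piece $S$ has phases in an interval of length $1/2$. For $0\le j\le n$, the twist $S(-j)$ lies in a shift of the heart. So $m_\sigma(S)\le\sqrt2\,|Z(S)|\le C\sum_{j=0}^n|B(S(-j))|$, and summing gives
$$m_\sigma(H^i_{\mathcal D}G)\le C\sum_{j=0}^n\big(h^i+h^{i+1}\big)(G(-j)).$$
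The analogous chain of aisles $\mathcal D(-j)$ gives the same bound with $(h^i+h^{i-1})(G(j))$ on the right.

By Lemma 3.2 and Serre duality, there is a $j_1$ with the following two properties. If $A\in\mathcal D$, then $H^{>0}(X,A\otimes V(j_1))=0$. If $A\in\mathcal D^\perp$, then $H^{\le0}(X,A\otimes V(-j_1))=0$. Now truncate $G(-j_1)$, respectively $G(j_1)$, at degree $d$, and apply the mass-Hom bound to the part that can contribute. $\square$

### 3.2. The construction

Let $\mathcal S$ be the interior of the set of stability conditions $\rho$ with $\rho^{(1)}\preceq\rho+1$. It contains $\sigma$.

**Proposition 3.4.** *There is a continuous map $\mathcal S\times[0,1)\to\mathcal S$, $(\rho,\lambda)\mapsto\rho_\lambda$, with $\rho_0=\rho$ and $Z_{\rho_\lambda}(E)=Z_\rho(E)-\lambda Z_\rho(E(-1))$. It is increasing in $\lambda$, and $\rho_\lambda\preceq\rho^{(-1)}+1$.*

*Proof.* Put $\rho'=\rho^{(-1)}+1$, so that $\rho\preceq\rho'\preceq\rho+1$. In this proof, write $(Z,\mathcal P)$, $(Z',\mathcal P')$ and $(Z_\lambda,\mathcal P_\lambda)$ for $\rho$, $\rho'$ and $\rho_\lambda$. Thus $Z_\lambda=Z+\lambda Z'$.

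*Existence.* The quadratic form $Q=\operatorname{Im}(Z'\overline Z)$ is nonnegative on $\rho$-semistable objects. On $\ker Z_\lambda$ it equals $\operatorname{Im}(\lambda)|Z'|^2$. Let $Q_0$ be a form that gives the support property for $\rho$. Suppose $\operatorname{Im}\lambda<0$. For all small $\eta>0$, the form $Q+\eta Q_0$ is negative definite on the kernels along the segment from $0$ to $\lambda$. This constructs $\rho_\lambda$ for $\operatorname{Im}\lambda<0$, continuously in $(\rho,\lambda)$, with $Q\ge0$ on its semistable objects.

Twisting is unipotent, so $Z\mapsto Z_\lambda$ is a linear isomorphism for $\lambda\ne1$. By varying $\rho$ in a ball inside $\mathcal S$, we lift a ball around $Z_\lambda$. Its radius stays bounded below as $\lambda$ approaches a point of $[0,1)$. So the family extends continuously to $\lambda\in[0,1)$. The inequality $Q\ge0$ persists, because stability is open and $Q$ is linear in $Z'$ once $Z_\lambda$ is fixed.

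*Monotonicity.* For real $\lambda$ we have $\frac{d}{d\lambda}\arg Z_\lambda=Q/|Z_\lambda|^2$. On a compact interval, the HN factors of a fixed object have finitely many classes, each with $Q\ge0$. So its lowest phase is nondecreasing.

*Upper bound.* By continuity, it suffices to deduce $\rho_\lambda\preceq\rho'$ from $\rho_\lambda\preceq\rho'+\frac12$. Suppose that $E\in\mathcal P_\lambda(>t)$ has lowest $\rho'$-HN factor $N$ of phase $t'\le t$. The fibre of $E\to N$ lies in
$$\mathcal P'(>t')\subset\mathcal P(>t'-1)\subset\mathcal P_\lambda(>t'-1).$$
Hence $N\in\mathcal P_\lambda(t',t'+\frac12]$, and $\operatorname{Im}(e^{-i\pi t'}Z_\lambda(N))>0$. But $N\in\mathcal P[t'-1,t']\cap\mathcal P'(t')$, which makes this number nonpositive. This is a contradiction.

Finally, $\rho_\lambda^{(1)}\preceq\rho+1\preceq\rho_\lambda+1$. The map $\rho\mapsto\rho_\lambda$ is open, so $\rho_\lambda\in\mathcal S$. $\square$

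These operations commute, by uniqueness of lifts. Given a tuple $\mathbf x=(x_1,\dots,x_k)$ of positive numbers, apply them to $\sigma$ with $\lambda_i=1/(1+x_i)$, and rescale. We obtain a cut
$$(\mathcal D_{\mathbf x},B_{\mathbf x}),\qquad B_{\mathbf x}=(\Delta+x_1)\cdots(\Delta+x_k)B,$$
with heart $\mathcal A_{\mathbf x}$ and numbers $h^i_{\mathbf x}$. It is symmetric in the $x_i$, and *the aisle grows as the $x_i$ decrease*. An entry $\infty$ is understood to be omitted. Proposition 3.4 gives
$$\mathcal D_{\mathbf x}(1)\subset\mathcal D_{\mathbf x}\subset\mathcal D_{\mathbf x,y}\subset\mathcal D_{\mathbf x}(1)[-1].\tag{3.1}$$

Points remain semistable of phase $1/2$, since their lowest phase cannot drop and their charge stays on the imaginary axis. Testing against points gives
$$\mathrm D^{\le-n}\subset\mathcal D_{\mathbf x}\subset\mathrm D^{\le0}.\tag{3.2}$$

Lemma 2.2 gives inequalities like those for the cohomology of a hyperplane section:
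$$(1+y)\,h^i_{\mathbf x}(G)\le h^i_{\mathbf x}(G(-1))+h^i_{\mathbf x,y}(G),\tag{3.3}$$
$$h^{i+1}_{\mathbf x}(G(-1))\le(1+y)\,h^{i+1}_{\mathbf x}(G)+h^i_{\mathbf x,y}(G),\tag{3.4}$$
$$y\,h_{\mathbf x}(G)\le h_{\mathbf x,y}(G)+h_{\mathbf x,2y}(G).\tag{3.5}$$

### 3.3. Twisting

Let $\mathbf x=(x_1\ge\dots\ge x_n)$ have length $n$. We call $G$ *$\mathbf x$-positive* if $G\in\mathcal A_{\mathbf y}$ for all $\mathbf y$ with $\mathbf x/2\le\mathbf y\le2\mathbf x$. For $I\subset\{1,\dots,n\}$, put $x_I=\prod_{i\in I}x_i$, and let $\mathbf x\setminus I$ be the tuple with these entries deleted.

**Lemma 3.5.** *There is a constant $C=C(n)$ such that every $\mathbf x$-positive $G$ satisfies*
$$x_I\,|\Delta^{n-|I|}B(G)|\le CB_{\mathbf x}(G),\qquad x_I\,h_{\mathbf x\setminus I}(G)\le CB_{\mathbf x}(G),\qquad|\Delta^kB_{\mathbf x}(G)|\le Cx_1^kB_{\mathbf x}(G).$$
*Moreover, $B_{\mathbf x}(G)>0$ if $G\ne0$.*

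*Proof.* The function $\mathbf y\mapsto B_{\mathbf y}(G)=\sum_Iy_I\Delta^{n-|I|}B(G)$ is multi-affine and nonnegative on the box. Its value at $\mathbf x$ is a combination of its values at the corners, with fixed positive weights. So the corner values are at most $CB_{\mathbf x}(G)$. This gives the first inequality, and the second follows by iterating (3.5). The third follows from the first and $\Delta^{n+1}=0$.

If $B_{\mathbf x}(G)=0$, then the Hilbert polynomial of $G$ vanishes. So $G$ is an object of a heart with central charge zero, and $G=0$. $\square$

**Lemma 3.6.** *There is a $\delta=\delta(n)\in(0,\frac12]$ with the following property. If $x_{i+1}\le x_i/4$ for all $i$, and $a\in\mathbb Z_{\ge0}$ and $y\in(0,\infty]$ satisfy $(a+1/y)x_1\le\delta$, then*
$$\mathcal D_{\mathbf x,y}(-a)\subset\mathcal D_{\mathbf x/2}.$$

*Proof.* By (3.1),
$$\mathcal D_{\mathbf x/2}(-1)[1]\subset\mathcal D_{x_1/2,\dots,x_{n-1}/2}\subset\mathcal D_{2\mathbf x},\qquad\mathcal D_{\mathbf x,y}[1]\subset\mathcal D_{y,x_1,\dots,x_{n-1}}\subset\mathcal D_{2\mathbf x}.$$
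By induction on $a$, we may therefore assume that $\mathcal D_{\mathbf x,y}(-a)$ and $\mathcal D_{\mathbf x/2}$ both lie between $\mathcal D_{2\mathbf x}$ and $\mathcal D_{2\mathbf x}[-1]$.

Let $Q$ be the truncation to $\mathcal D_{\mathbf x/2}^\perp$ of an object of $\mathcal D_{\mathbf x,y}(-a)$. By Lemma 2.1, $Q[1]$ is $\mathbf x$-positive and
$$(1+\Delta/y)(1-\Delta)^{-a}B_{\mathbf x}(Q[1])\le0.$$
By Lemma 3.5, the left side equals $(1+O(\delta))B_{\mathbf x}(Q[1])$. For small $\delta$, this forces $Q=0$. $\square$

**Corollary 3.7.** *Put $u=\delta/(a+1/x_1)$. If each entry of $(u,x_2,\dots,x_n)$ is at least four times the next, then*
$$\mathcal D_{\mathbf x}(-a)[1]\subset\mathcal D_{u/2,\,x_2/2,\dots,\,x_{n-1}/2}.$$

*Proof.* Adjoin the entry $u$ and apply Lemma 3.6 with $y=x_1$. Then delete the last entry using (3.1). $\square$

### 3.4. Comparison with slope stability

Normalize degrees so that $\deg\mathcal O(1)=1$. Let $\mu_{\min}$ denote the minimal slope of a torsion-free quotient; it is $+\infty$ for torsion sheaves. There are rational numbers $b>0$ and $\mu_0$ with
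$$\Delta^nB=b\operatorname{rk},\qquad\Delta^{n-1}B=b\,(\deg-\mu_0\operatorname{rk}).$$
Replacing $\sigma$ by $\sigma^{(-j)}$ increases $\mu_0$ by $j$.

**Lemma 3.8.** *Fix $x>0$, put $\mu=\mu_0-1/x$, and let $G\in\mathrm D^{\le0}$.*

1. *If $G\in\mathcal D_{x,\mathbf z}$ for some $\mathbf z$ of length $n-1$, then $\mu_{\min}(\mathcal H^0G)\ge\mu$.*
2. *If $\mu_{\min}(\mathcal H^0G)>\mu$, then $G\in\mathcal D_{x,\mathbf z}$ for all sufficiently small $\mathbf z$ of length $n-1$.*

*Proof.* Let $\overline{\mathcal D}=\bigcup_{\mathbf z}\mathcal D_{x,\mathbf z}$. By Lemmas 3.2 and 3.6, every sheaf lies in $\mathcal D_{\mathbf y}$ for some $\mathbf y$ of length $n$. So (3.1) and (3.2) give $\mathrm D^{\le-1}\subset\overline{\mathcal D}\subset\mathrm D^{\le0}$. Consequently $\mathcal T=\overline{\mathcal D}\cap\operatorname{Coh}(X)$ is a torsion class, and $G\in\overline{\mathcal D}$ if and only if $\mathcal H^0G\in\mathcal T$.

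Take $\mathbf z=(z,\dots,z)$. As $z\to0$, the functional $B_{x,\mathbf z}$ tends to $xb(\deg-\mu\operatorname{rk})$. On a fixed nonzero torsion sheaf it is eventually positive, by inspection of its leading term in $z$.

A sheaf in $\mathcal T$ lies in $\mathcal A_{x,\mathbf z}$ for small $z$, so it has slope at least $\mu$. A nonzero sheaf in $\mathcal T^\perp$ lies in $\mathcal A_{x,\mathbf z}[-1]$ for small $z$, so it has positive rank and slope at most $\mu$. Both claims follow. $\square$

## 4. Descent along Frobenius

In this section and in Section 5.1, the field has characteristic $p>0$ and $H+K_X$ is ample. We also assume:

- **(F1)** $\mu_{\min}(T_X)>0$;
- **(F2)** $X$ is globally F-regular.

By (F1), semistable sheaves are strongly semistable [MR]. Hence $\mu_{\min}$ is additive under tensor products and is multiplied by $p$ under Frobenius pullback; see [RR] and [La, §2, §6]. By (F2), $X$ is Frobenius split and $\chi(\mathcal O_X)=1$ [SS].

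Let $q=p^e$. Let $F$ be the $q$-power absolute Frobenius, and let $F_!$ be the left adjoint of $F^*$. We call a tuple $\mathbf x$ of length $n$ *$R$-sparse* if
$$x_1\le1/R,\qquad x_2\le1/(Rq),\qquad x_{i+1}\le x_i/R\ \text{ for all }i.$$

### 4.1. The main estimate

The next statement is where positivity of $T_X$ enters. The entry $x_1$ is *not* required to be small compared with $1/q$, and this is what makes our inequalities sharp at $\mathcal O_X$.

**Proposition 4.1.** *There are integers $K$ and $R$, depending only on $(X,H)$, such that $F^*F_!\,\mathcal D_{\mathbf x}\subset\mathcal D_{\mathbf x/K}$ for every $q$ and every $R$-sparse $\mathbf x$.*

*Proof.* For $q=p$, the functor $F^*F_*$ is filtered by tensor products with the truncated symmetric powers of $\Omega_X$ [Su]. So its left adjoint $F^*F_!$ is filtered by tensor products with their duals $V_l$, for $0\le l\le n(p-1)$. Differentiation identifies $V_l$ with the truncated symmetric power of $T_X$, which is a quotient of $T_X^{\otimes l}$.

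By induction on $e$, it suffices to prove that $W\otimes\mathcal D_{\mathbf x}\subset\mathcal D_{\mathbf x/K}$ for
$$W=V_{l_0}\otimes V_{l_1}^{(p)}\otimes\dots\otimes V_{l_d}^{(p^d)},\qquad l_d\ne0,\quad d<e.$$
Here the superscripts denote Frobenius pullbacks.

Choose $a_1$ so that each $V_l$ has a resolution whose first $n$ terms are sums of bundles $\mathcal O(-j)$ with $j\le a_1$. Put $a=2a_1p^d\le a_1q$. Then $W$ has such a resolution with $j\le a$. By (3.1), (3.2) and (F1),
$$W(a)\otimes\mathcal D_{\mathbf x}\subset\mathcal D_{\mathbf x},\qquad\mu_{\min}(W)\ge\theta a,$$
where $\theta\in(0,1]$ depends only on $(X,H)$.

If $\theta a<n^2$, the claim follows from Lemma 3.6 for large $R$. Otherwise put $s=\lfloor\theta a/n\rfloor\ge n$. Let $G\in W\otimes\mathcal D_{\mathbf x}$. By the two parts of Lemma 3.8,
$$G(-(n-1)s)\in\mathcal D_{x_1,z_2,\dots,z_n}$$
for some $z_i$ depending on $G$. We may assume $z_i<x_i/K$ and $z_{i+1}\le z_i/4$.

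We now raise the $z_i$ one at a time, spending a twist by $s$ at each step. More precisely, we prove by induction on $i$ that
$$G(-(n-i)s)\in\mathcal D_{x_1,\,x_2/K,\dots,\,x_i/K,\,z_{i+1},\dots,\,z_n}.\tag{4.1}$$
The case $i=n$ is the proposition.

Fix $i\ge2$. Let $\mathcal D\langle y\rangle$ be the aisle in (4.1) with its $i$-th entry replaced by $y$. Its functional is $(\Delta+y)B'$, where $B'$ does not depend on $y$. If $R$ is large compared with $K$ and $a_1$, then Corollary 3.7 gives
$$\mathcal D\langle z_i\rangle(-2a)[1]\subset\mathcal D\langle x_i\rangle.$$
Hence the aisles $\mathcal D\langle y\rangle(j)$, for $z_i\le y\le x_i$ and $|j|\le a$, form a close family.

Put $y=x_i/K$, and let $J$ be the set of integers in $[-(n-i+1)s,\,-(n-i)s]$. We know that $G(a)\in\mathcal D\langle x_i\rangle$. By the inductive hypothesis, $G(j)\in\mathcal D\langle z_i\rangle$ for $j\in J$. Let $Q$ be the truncation of $G$ to the right orthogonal of $\mathcal D\langle y\rangle((n-i)s)$, and consider the polynomial $f(j)=-B'(Q(j))$. Lemma 2.1 gives
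$$-y\,f(j)\le\Delta f(j)\le-z_i\,f(j)\quad(j\in J),\qquad\Delta f(a)\le-x_i\,f(a).$$

In particular, $f\ge0$ on $J$. Let $M=\max_Jf$, so that $|\Delta f|\le yM$ on $J$. The polynomial $\Delta f$ has degree less than $n$, and $s\ge\theta a/2n$. Lagrange interpolation therefore gives $|\Delta f|\le C_1yM$ on $[-a,a]$, with $C_1=C_1(n,\theta)$.

Choose $K>2C_1$. Since $ay\le a_1/R$, we have $f(a)\ge M/2$ for large $R$. Then
$$x_iM/2\le-\Delta f(a)\le C_1x_iM/K,$$
so $M=0$. Thus $f=0$, and the Hilbert polynomial of $Q$ vanishes. Since $Q(a)$ lies in the heart of $\mathcal D\langle x_i\rangle$, we get $Q=0$. This proves (4.1). $\square$

**Proposition 4.2.** *For rational $R$-sparse $\mathbf x$, there is an aisle $\mathcal U_{\mathbf x}$ with $\mathcal U_{\mathbf x}^\perp=\{E:F^*E\in\mathcal D_{\mathbf x}^\perp\}$. It satisfies*
$$F^*E\in\mathcal D_{\mathbf x}\ \Longrightarrow\ E\in\mathcal U_{\mathbf x}\ \Longrightarrow\ F^*E\in\mathcal D_{\mathbf x/K}.$$

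*Proof.* Extend our t-structures to $\mathrm D_{qc}(X)$ by ind-completion. The heart $\mathcal A_{\mathbf x}$ is noetherian, so it is closed under subobjects in the extended heart [HLR, §2.3].

Consider the t-structure on $\mathrm D_{qc}(X)$ generated by $F_!\mathcal D_{\mathbf x}$. Let $A\to E\to N$ be the truncation triangle of an object $E\in\mathrm D^b(X)$. By adjunction, $F^*N$ has $\mathcal D_{\mathbf x}$-degrees at least $1$. By Proposition 4.1, $F^*A$ lies in the extension of $\mathcal D_{\mathbf x/K}$. Sparseness and (3.1) give $\mathcal D_{\mathbf x/K}\subset\mathcal D_{\mathbf x}[-1]$, so $F^*A$ has degrees at most $1$.

It follows that $F^*A$ agrees with $F^*E$ in degrees at most $0$, and that $H^1(F^*A)\subset H^1(F^*E)$. So $F^*A$ is perfect, and $A$ is perfect by faithful flatness. The t-structure therefore restricts to $\mathrm D^b(X)$.

If $F^*E\in\mathcal D_{\mathbf x}$, then $F^*A\cong F^*E$, so $N=0$. This proves the first implication. Boundedness follows from it and from the description of $\mathcal U_{\mathbf x}^\perp$. $\square$

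### 4.2. The descended stability conditions

Put $L=4K$. From now on, *sparse* means rational and $R$-sparse for a sufficiently large $R$, which still depends only on $(X,H)$. For sparse $\mathbf x$ and $|j|\le4$, put
$$\mathcal U_j=\mathcal U_{L^j\mathbf x},\qquad\beta_j=B_{L^j\mathbf x}\circ F^*.$$
The aisles $\mathcal U_j$ decrease with $j$. By (3.1) and Proposition 4.2, $\mathcal U_{-4}[1]\subset\mathcal U_4$. Define
$$\mathcal E_j=\mathcal U_{j+1}\cap\mathcal U_{j-1}^\perp[1]\quad(|j|\le3),\qquad\mathcal W=\mathcal U_{-2}\cap\mathcal U_2^\perp.$$
Then $\mathcal W\subset\mathcal E_{-3}\cap\mathcal E_3[-1]$.

Let $E\in\mathcal E_j$, and put $\mathbf y=L^j\mathbf x$. Then $F^*E\in\mathcal D_{4\mathbf y}\cap\mathcal D_{\mathbf y/4}^\perp[1]$. By Lemma 3.6, $(F^*E)(d)$ is $\mathbf y$-positive for $|d|\le\delta/4y_1$. So $\beta_j(E)>0$ if $E\ne0$, and Lemmas 3.3 and 3.5 give
$$|B_{\mathbf z}(F^*E)|\le C\beta_j(E)\quad\text{for }L^{-4}\mathbf x\le\mathbf z\le L^4\mathbf x,\tag{4.2}$$
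$$m_\sigma\big((F^*E)(d)\big)\le C\beta_j(E)/(x_1\cdots x_n)\quad\text{for }|d|\le\delta/(8L^3x_1).\tag{4.3}$$
Here $C$ is independent of $q$, $\mathbf x$ and $E$.

Since $X$ is Frobenius split, $\operatorname{Ext}^*(A,E)$ injects into $\operatorname{Ext}^*(F^*A,F^*E)$. So (4.3) implies
$$\dim\operatorname{Ext}^*(A,E)+\|E\|\le C_{A,q,\mathbf x}\,\beta_j(E).\tag{4.4}$$
The norm now refers to the lattice $\Lambda$ of Section 2.4. The $\beta_j$ factor through $\Lambda$, because $\operatorname{ch}_k(F^*E)=q^k\operatorname{ch}_k(E)$.

**Theorem 4.3.** *For sparse $\mathbf x$, there is a stability condition $\tau_{\mathbf x}=(\beta_{-3}+i\beta_0,\ \mathcal Q)$ with a mass-Hom bound. It has the following properties.*

1. *There is an $\eta>0$, independent of $q$ and $\mathbf x$, such that $\mathcal U_2\subset\mathcal Q(>\eta)$ and $\mathcal Q(>-\eta)\subset\mathcal U_{-2}$. In particular, $\mathcal Q(-\eta,\eta)\subset\mathcal W$.*
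2. *For fixed $q$, all the $\tau_{\mathbf x}$ lie in one connected component of $\operatorname{Stab}_\Lambda(X)$.*
3. *For fixed $q$ and sufficiently small $x_1$, the stability condition $\tau_{\mathbf x}$ is geometric.*

*Proof.* *The heart.* Let $\mathcal B$ be the heart of $\mathcal U_{-3}$. Let $\mathcal T\subset\mathcal B$ consist of the objects all of whose nonzero quotients have $\beta_0>0$. Let $\mathcal F\subset\mathcal B$ consist of those all of whose subobjects have $\beta_0\le0$. We claim that $(\mathcal T,\mathcal F)$ is a torsion pair.

The functional $\beta_0$ is positive on nonzero objects of $\mathcal B\cap\mathcal U_1\subset\mathcal E_0$. It is negative on nonzero objects of $\mathcal B\cap\mathcal U_{-1}^\perp\subset\mathcal E_0[-1]$. To maximize $\beta_0$ over subobjects of $E\in\mathcal B$, we may therefore restrict to subobjects in the torsion class $\mathcal B\cap\mathcal U_{-1}=\mathcal E_{-2}$.

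On these subobjects, $\beta_{-2}$ is bounded by its value on the largest one. So they have finitely many classes, by (4.4). Choose a maximizer $A$ among them with $\beta_{-2}(A)$ minimal. Then $A\in\mathcal T$ and $E/A\in\mathcal F$, which proves the claim.

Let $\mathcal A=\langle\mathcal F[1],\mathcal T\rangle$. Then $\beta_0\ge0$ on $\mathcal A$, and the aisle of $\mathcal A$ lies between $\mathcal U_1$ and $\mathcal U_{-1}$.

*The central charge.* Put $\ell=\beta_{-3}$. The torsion classes $\mathcal A\cap\mathcal U_{-2}[1]\subset\mathcal A\cap\mathcal U_2$ filter each $E\in\mathcal A$, with pieces
$$E_+\in\mathcal W[1],\qquad E_0\in\mathcal E_0,\qquad E_-\in\mathcal W\cap\mathcal T.$$
If $E\ne0$ and $\beta_0(E)=0$, then $E=E_+$ and $\ell(E)<0$. So $\ell+i\beta_0$ is a stability function. By (4.2) and (4.4), Lemma 2.3 applies, with $C'$ independent of $q$ and $\mathbf x$. This constructs $\tau_{\mathbf x}$. The mass-Hom bound follows from (2.1) and (4.4).

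*Proof of (1).* A quotient $N$ of an object of $\mathcal A\cap\mathcal U_2$ has $N_-=0$, so $\ell(N)\le C'\beta_0(N)$. Dually, a subobject of an object of $\mathcal A\cap\mathcal U_{-2}^\perp[1]$ has $\ell\ge-C'\beta_0$. These inequalities bound the extreme phases as required.

*Proof of (2).* Suppose that all ratios $x_i'/x_i$ are within $\epsilon$ of $1$. By (4.2), multi-affineness and (2.1), the two central charges differ by $O(\epsilon)$ times the mass on $\tau_{\mathbf x}$-semistable objects. For $\epsilon$ below a uniform bound, $\tau_{\mathbf x}$ therefore deforms to the central charge of $\tau_{\mathbf x'}$, and its slicing moves by less than $\eta$.

The deformed aisle at phase $0$ and the aisle of $\tau_{\mathbf x'}$ both lie between $\mathcal U_2$ and $\mathcal U_{-2}$. So the deformation is $\tau_{\mathbf x'}$, by Lemma 2.1. The inequalities that define sparseness cut out a convex set, and (2) follows.

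*Proof of (3).* Here constants may depend on $q$, but not on $\mathbf x$. The sheaf $F^*\mathcal O_{\rm pt}$ has finite length, so $\mathcal O_{\rm pt}\in\mathcal U_2\cap\mathcal U_{-2}^\perp[1]$. Its phases therefore lie in $[\eta,1-\eta]$, and its mass is at most $Cx_1\cdots x_n$.

Let $A$ be a stable factor of $\mathcal O_{\rm pt}$. By (2.1), (4.3) and Frobenius splitting,
$$\dim H^*(X,A(d))\le C\quad\text{for }|d|\le c/x_1.$$
By (3.2), the cohomology sheaves of $A$ lie in degrees $[-n,0]$. The Beilinson resolution on the ambient projective space now shows that all such $A$ form a bounded family. So their cohomology sheaves have bounded regularity and finitely many Hilbert polynomials. For small $x_1$, the displayed bound forces these polynomials to be constant.

A simple object with finite support and no negative self-extensions is a shift of a skyscraper sheaf. Skyscraper sheaves lie in $\mathcal A$, so no shift occurs. Comparing classes, we see that $\mathcal O_{\rm pt}$ is stable. All points lie in $\mathcal A$ and have the same class, so they have the same phase. $\square$

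## 5. Splitting off the structure sheaf

**Definition 5.1.** Let $(Z,\mathcal P)$ be a stability condition on $X$. We say that $\mathcal O_X$ is *light* if it is stable and
$$|Z(\mathcal O_X)\operatorname{rk}E|\le\tfrac12|Z(E)|$$
for all stable $E\not\cong\mathcal O_X$ whose phase lies in some neighbourhood of that of $\mathcal O_X$.

We first produce stability conditions for which $\mathcal O_X$ is light, and then use them to reach the boundary. Theorems A and B are proved at the end of the section.

### 5.1. An asymptotic vanishing theorem

**Lemma 5.2.** *There is a $c>0$ with the following property. For every large $q$ there is a $d_q\in[cq,q]$ such that $F_*\mathcal O(d_q)$ has at least $cq^n$ direct summands $\mathcal O_X$. Dually, $F_*(\omega_X(-d_q))$ has at least $cq^n$ direct summands $\omega_X$.*

*Proof.* The section ring $S$ of $H$ is strongly F-regular [SS]. By the theorem of Aberbach and Leuschke [AL], $F_*S$ has a free summand of rank at least $c'q^{n+1}$, which we may take to be graded.

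This gives a total of at least $c'q^{n+1}$ summands $\mathcal O_X$ in the bundles $F_*\mathcal O(d)$, $d\in\mathbb Z$. Such a summand requires both $dH$ and $(1-q)K_X-dH$ to be effective, so $0\le d\le q$. Take the $d$ with the most summands. Their number is at most $\dim H^0(X,\mathcal O(d))$, which gives the lower bound on $d$. $\square$

We now choose parameters. Twist $\sigma$ so that $\mu_0>2R$; this does not affect $K$ or $R$. Fix small, rapidly decreasing rational numbers $\xi_2,\dots,\xi_n$, and put $x_i=\xi_i/q$ for $i\ge2$. Then
$$B_{\mathbf x}(\mathcal O_X)=b\,(1-x_1\mu_0)+O(1/q).$$
This is an affine function of $x_1$ with rational coefficients. Let $x_1$ be its zero, so that $x_1\to1/\mu_0$ as $q\to\infty$.

For large $q$, the tuple $\mathbf x$ is sparse and $\beta_0(\mathcal O_X)=0$. The number $\ell(\mathcal O_X)=\beta_{-3}(\mathcal O_X)$ is bounded independently of $q$. Lemma 3.8, applied with $x=1/(2\mu_0)$ and with $x=L^2x_1$, shows that $\mathcal O_X\in\mathcal W$.

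**Proposition 5.3.** *For large $q$, every $E\in\mathcal W$ satisfies*
$$\sum_{i\ne0}\Big(\dim\operatorname{Ext}^i(E,\mathcal O_X)+\sum_{d=0}^n\dim H^i(X,E(d))\Big)\le C\,\ell(E)/q,\tag{5.1}$$
$$|\chi(E\otimes V)-\operatorname{rk}(E)\chi(V)|\le C_V\,\ell(E)/q^{1/n}\quad\text{for every vector bundle }V.\tag{5.2}$$
*The constants are independent of $q$ and $E$.*

*Proof.* Put $G=F^*E$, $\ell=\ell(E)$, $\mathbf y=L^{-3}\mathbf x$ and $\mathbf z=L^3\mathbf x$. Write $\mathbf y_{>k}=(y_{k+1},\dots,y_n)$, and similarly for $\mathbf z$. The object $G$ is $\mathbf y$-positive, and $G[1]$ is $\mathbf z$-positive. So Lemma 3.5 and (4.2) give $|\Delta^nB(G)|\le C\ell$ and
$$h_{\mathbf y_{>k}}(G)+h_{\mathbf z_{>k}}(G)+|\Delta^{n-k}B(G)|\le C\ell\,q^{k-1}\qquad(1\le k\le n).\tag{5.3}$$
The exponent is $k-1$ rather than $k$ because $x_1$ stays bounded away from zero.

Let $0\le j\le(n+2)q$. Corollary 3.7 gives $\mathcal D_{\mathbf y}(-j)[1]\subset\mathcal D_{\mathbf z_{>1}}\subset\mathcal D_{\mathbf z}$. Since $G\in\mathcal D_{\mathbf y}\cap\mathcal D_{\mathbf z}^\perp$, it follows that
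$$G(j)\in\mathcal A_{\mathbf y},\qquad G(-j)[1]\in\mathcal A_{\mathbf z_{>1}}.$$

Now delete the entries one at a time. At each step, sum (3.3) or (3.4) over the twists between $0$ and $\pm j$, and use (5.3) for the initial term. The factors $(1+z_k)^j$ that arise from (3.4) are bounded, because only $k\ge2$ occurs. By induction on $k$, we obtain
$$\sum_{i\ne0}h^i_{\mathbf y_{>k}}(G(j))+\sum_{i\ne k}h^i_{\mathbf z_{>k}}(G(-j))\le C\ell\,q^{k-1}\qquad(1\le k\le n).\tag{5.4}$$

Take $k=n$ and apply Lemma 3.3. For $cq\le j\le(n+1)q$, we get
$$\sum_{i\ne0}\dim H^i(X,G(j))+\sum_{i\ne n}\dim H^i(X,G\otimes\omega_X(-j))\le C\ell\,q^{n-1}.$$
By Lemma 5.2 and the projection formula, $H^i(X,G(dq+d_q))$ contains $cq^n$ copies of $H^i(X,E(d))$. Likewise, $H^i(X,G\otimes\omega_X(-d_q))$ contains $cq^n$ copies of $H^i(X,E\otimes\omega_X)$. Serre duality now gives (5.1).

For (5.2), note that (5.3) implies $|B(G(j))|\le C\ell\,(q^{n-1}+j^n)$ for $0\le j\le(n+2)q$. By (5.4), the same bound holds for $h(G(j))$.

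Let $t\le q^{1/n}$ be a power of $p$, and let $E_t$ be the pullback of $E$ by the $t$-power Frobenius. Apply Lemma 5.2 for $q'=q/t$, together with Lemma 3.3. This yields
$$\sum_{d=0}^n\dim H^*(X,E_t(d))\le C\ell\,(q^{n-1}+q'^{\,n})/q'^{\,n}\le 2C\ell.$$
The bundles $\mathcal O(d)$, $0\le d\le n$, classically generate $\mathrm D^b(X)$. Hence $|\chi(E_t\otimes V)|\le C_V\ell$. On the other hand,
$$\chi(E_t\otimes V)=\sum_{k=0}^nt^k\int\operatorname{ch}_k(E)\operatorname{ch}(V)\operatorname{td}_X.$$
Interpolating at the $n+1$ largest values of $t$ bounds the coefficient of $t^k$ by $C_V\ell\,q^{-k/n}$. Setting $t=1$ gives (5.2). $\square$

**Corollary 5.4.** *For large $q$, the sheaf $\mathcal O_X$ is light for $\tau_{\mathbf x}$. If $X$ is the special fibre of a family as in Proposition 2.4, then the structure sheaf is also light for $\tilde\tau_{\mathbf x}$.*

*Proof.* Let $E\in\mathcal W$ satisfy $\ell(E)\le\ell(\mathcal O_X)$ and $\operatorname{rk}E\le0$. For large $q$, Proposition 5.3 gives $H^*(X,E(d))=0$ for $0\le d\le n$, so $E=0$. Hence $\mathcal O_X$ is not an extension of two nonzero objects of $\mathcal W$.

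Both truncations of $\mathcal O_X$ at phase $0$ lie in $\mathcal W$, so one of them vanishes. Since the central charge of $\mathcal O_X$ is real and positive, it follows that $\mathcal O_X\in\mathcal Q(0)$. As $\mathcal Q(0)\subset\mathcal W$, the sheaf $\mathcal O_X$ is stable.

Let $E\not\cong\mathcal O_X$ be stable, with phase in $(-\eta,\eta)$. Then $E\in\mathcal W$. By Proposition 5.3, the dimensions of $\operatorname{Hom}(\mathcal O_X,E)$ and $\operatorname{Hom}(E,\mathcal O_X)$ both differ from $\operatorname{rk}E$ by at most $Cq^{-1/n}\ell(E)$. One of these spaces vanishes, so
$$|\operatorname{rk}E|\le Cq^{-1/n}\,\ell(E).$$
Since $\ell(\mathcal O_X)$ is bounded, $\mathcal O_X$ is light for large $q$.

For $\tilde\tau_{\mathbf x}$, the structure sheaf is stable by Proposition 2.4. The estimates (5.1) and (5.2) pass from a semistable special fibre to the generic fibre by semicontinuity, so the same argument applies. $\square$

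### 5.2. From a light object to a boundary point

In this subsection $X$ is complex, $\mathcal O=\mathcal O_X$ is exceptional, and stability conditions are numerical and have mass-Hom bounds. We identify $\mathrm D^b(X)/\langle\mathcal O\rangle$ with $\mathcal O^\perp$ by the functor $\Pi E=\operatorname{Cone}(\mathrm R\Gamma(E)\otimes\mathcal O\to E)$.

**Lemma 5.5.** *Suppose that $\mathcal O$ is light for $\tau=(Z,\mathcal P)$, with phase $t$. Put $\mathcal A=\mathcal P(t,t+1]$ and $Z_s=Z-sZ(\mathcal O)\operatorname{rk}$.*

1. *For $0\le s<1$, the pairs $(Z_s,\mathcal A)$ form a path of stability conditions $\tau_s$. There is a $C$, independent of $s$, such that $m_\tau(E)\le C|Z_s(E)|$ for every $\tau_s$-stable $E$ that is not a shift of $\mathcal O$.*
2. *The charge $Z_1$ and the image of $\mathcal A$ define a stability condition $\bar\tau$ on $\mathcal O^\perp$ with a mass-Hom bound.*

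*Proof.* Rotate so that $t=0$, and write $Z_s=\ell_s+i\beta$. For small $\epsilon$, every stable $S\not\cong\mathcal O$ in $\mathcal P(-\epsilon,\epsilon)$ satisfies
$$\ell_s(S)\ge|Z(S)|/4\qquad(0\le s\le1).\tag{5.5}$$
For $s<1$, Lemma 2.3 therefore applies to the torsion classes $\mathcal P(1-\epsilon,1]\subset\mathcal P[\epsilon,1]$, with $C'$ independent of $s$.

A $\tau_s$-stable object $E\not\cong\mathcal O[1]$ of $\mathcal A$ is either simple in $\mathcal P(1)$ or has no nonzero subobject in $\mathcal P(1)$. In both cases, $\mathcal O[1]$ is not among its $\tau$-stable factors. So (2.1) and (5.5) give (1).

The object $\mathcal O[1]$ is simple in $\mathcal A$. Hence the Serre quotient of $\mathcal A$ by it is the heart of a bounded t-structure on $\mathrm D^b(X)/\langle\mathcal O\rangle$ [AGH, §2]. By (5.5), $Z_1$ is a stability function on this heart.

Subobjects in the quotient lift to subobjects $A\subset E$ in $\mathcal A$. The classes of $A_+$ and $A_0$ are bounded as in Lemma 2.3, and (5.5) gives $\|A_-\|\le C\ell_1(A_-)$. So HN filtrations exist.

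Every stable object of the quotient has a lift $E$ without $\mathcal O[1]$ among its $\tau$-stable factors. The proof of (2.1) gives $m_\tau(E)\le C|Z_1(E)|$ for such a lift. For $A\in{}^\perp\mathcal O$, the groups $\operatorname{Ext}^*(A,E)$ are unchanged in the quotient, and every object of the quotient is represented by such an $A$. This proves the mass-Hom bound and the support property. $\square$

**Proposition 5.6.** *If $\mathcal O$ is light for $\tau$, then there is a path starting at $\tau$ with properties (2) and (3) of Theorem B.*

*Proof.* *Rotating by a fixed angle.* Fix a small $\epsilon>0$. Follow the path of Lemma 5.5(1) until $w=Z(\mathcal O)$ is so small that
$$1+|\operatorname{rk}S|+\dim\operatorname{Ext}^*(\mathcal O,S)+\dim\operatorname{Ext}^*(S,\mathcal O)\le\epsilon\,|Z(S)|/|w|\tag{5.6}$$
for every stable $S$ that is not a shift of $\mathcal O$. This does not change $\bar\tau$, and we keep the name $\tau=(Z,\mathcal P)$.

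Put $\theta=1/10$ and $w'=\cos(\pi\theta)e^{i\pi\theta}w$. Deform $\tau$ to a stability condition $\tau'$ with central charge $Z'=Z+(w'-w)\operatorname{rk}$. The slicing moves by at most $\theta$.

The $\tau'$-stable factors of $\mathcal O$ have $\tau$-phases within $2\theta$ of $t$. So their total $\tau$-mass is less than $2|w|$. By (5.6), $\mathcal O$ is $\tau'$-stable, of phase $t+\theta$.

Let $E\not\cong\mathcal O$ be $\tau'$-stable, with phase near $t+\theta$. Suppose its $\tau$-stable factors are $k$ copies of $\mathcal O$ and other objects of total mass $M$. By (5.6), both $\operatorname{Hom}(\mathcal O,E)$ and $\operatorname{Hom}(E,\mathcal O)$ have dimension at least $k-\epsilon M/|w|$. One of them vanishes, so $|w\operatorname{rk}E|\le2\epsilon M$. Since $|Z(E)|\ge M/2$, the sheaf $\mathcal O$ is light for $\tau'$.

The quotients $\bar\tau$ and $\bar\tau'$ have the same central charge. Moreover, $\mathcal P(>t+1)\subset\mathcal P'(>t+\theta)\subset\mathcal P(>t)$. So $\bar\tau'=\bar\tau$ by Lemma 2.1.

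*Reaching the glued region.* By repeating this step, we make the phase $t$ of $\mathcal O$ arbitrarily large without changing $\bar\tau$. For $E\in\mathcal P(0,1]$, the $\bar\tau$-phases of $\Pi E$ lie in $(-1,2]$. The inclusion of $\mathcal O^\perp$ has bounded t-amplitude [HLR, Prop. 2.13]. So the cohomology sheaves of $\Pi E$ lie in degrees $[-a,a]$, with $a$ independent of $t$.

Take $t>a+2$. Since $H^i(X,E)=0$ for $i<t-1$, the connecting map $\Pi E\to\mathrm R\Gamma(E)\otimes\mathcal O[1]$ vanishes. Thus
$$E\cong\Pi E\oplus(\mathrm R\Gamma(E)\otimes\mathcal O).$$
It follows that every stable object lies in $\mathcal O^\perp$ or is a shift of $\mathcal O$. The same degree bound shows that a stable $E\in\mathcal O^\perp$ has no nonzero map to a shift of $\mathcal O$ of phase at most $\phi(E)+1$.

Therefore $\tau$ restricts to both factors of $\langle\mathcal O^\perp,\mathcal O\rangle$, and each of its slices is the direct sum of the two restricted slices. We may now increase the phase of $\mathcal O$ indefinitely, while fixing its mass and the restriction to $\mathcal O^\perp$. The vanishing just proved persists. It allows HN filtrations of the two components of any object to be merged, so we obtain a path of stability conditions.

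Along this path, both restrictions are constant modulo $\mathbb C$, the relative mass is constant, and the relative phase tends to $+\infty$. By the convergence criteria of [HLR, §5], the path converges to the generic admissible point with decomposition $\langle\mathcal O^\perp,\mathcal O\rangle$ and normalized period $i$. $\square$

### 5.3. Proof of Theorems A and B

Let $X$ be a complex Fano manifold, and let $H=-dK_X$ be very ample, with $d\ge2$. By Yau's theorem [Ya], the class of $H$ contains a Kähler form of positive Ricci curvature. The Ricci tensor is the mean curvature of $T_X$, so every nonzero torsion-free quotient of $T_X$ has positive degree. Thus $\mu_{\min}(T_X)>0$.

Spread out $X$ over a finitely generated ring $A\subset\mathbb C$ that is smooth over $\mathbb Z$. After shrinking $\operatorname{Spec}A$, the closed fibres satisfy (F1) by openness of semistability, and (F2) by [SS, Thm. 1.2]. Choose a point $A\to k=\overline{\mathbb F}_p$.

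Send étale coordinates at this point to algebraically independent lifts in the Witt ring $W(k)$. This gives an injection $A\to W(k)$. The algebraic closure of the fraction field of $W(k)$ is isomorphic to $\mathbb C$ over $A$. So $X$ is the geometric generic fibre of a family over $W(k)$ whose special fibre satisfies (F1) and (F2).

By Theorem 4.3, Proposition 2.4 and Corollary 5.4, there is a path of numerical stability conditions on $X$, with mass-Hom bounds, that starts at a geometric stability condition and ends at one for which $\mathcal O_X$ is light. Theorem A now follows from Lemma 5.5(2), and Theorem B from Proposition 5.6. $\square$
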